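# No controller needed: undecidability for timed networks and linear constraint loops

Claude

*Autonomous unpublished manuscript*

## Abstract

Networks of arbitrarily many identical timed processes without a controller have a decidable safety problem, and in discrete time a decidable liveness problem. We show that they can nevertheless simulate Turing machines exactly, using one clock per process and pairwise handshakes. It is undecidable whether all processes can reach a target location, and model checking becomes undecidable under fairness, or under clock invariants with time divergence. The same construction shows that discrete-time liveness is EXPTIME-complete, closing a gap left by Aminof, Rubin, Spegni and Zuleger.

The main tool is a simulation of a Turing machine by a single convex polyhedral relation, based on linear programming duality. It also shows that reachability, and termination from given initial states, are undecidable for single-path linear constraint loops.

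## 1. Introduction

### The model

A *timed network* has finitely many locations (one of them initial), clocks and rules. A rule is a tuple of edges. An edge has a source, a target, a guard comparing clocks with natural numbers, and a set of clocks to reset.

In the network of size $n\ge1$, all $n$ processes start in the initial location, each with its own clocks set to zero. There is no controller. In one step, either distinct processes simultaneously take the edges of a rule, or all clocks advance by the same amount. This amount is real in *dense time* and equals 1 in *discrete time*. A run is *divergent* if its elapsed time is unbounded. An *invariant* is an upper bound on a clock in a location, beyond which time cannot pass. Networks have no invariants unless we say so.

A network is **simple** if it has one clock $c$, every rule has one or two participants, every guard is $c=0$, $c=1$ or *true*, and every edge resets $c$. A simple network is a timed Petri net in the sense of [1], with one token per process.

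### Previous results

With a controller, liveness is undecidable [3, 5], and so is safety with two dense-time clocks [2]. Without a controller, the known results are positive.

- Abdulla, Atig, Ciobanu, Mayr and Totzke [1] proved that *universal safety* (no process reaches a bad location, for any $n$) is PSPACE-complete for one clock and unary constants. They asked about several clocks.
- André, Jacobs, Karra and Sankur [6] gave an EXPSPACE upper bound for several clocks and left lower bounds open. For the weaker communication by location guards, they also decided global reachability properties, which constrain all processes at once.
- Aminof, Rubin, Spegni and Zuleger [5] studied *liveness*: does every infinite trace of a single process, for every $n$, satisfy a given LTL formula? In discrete time they proved it PSPACE-hard and in EXPTIME, and left the gap open.
- Without clocks, the *cut-off problem* (can all processes reach a target, for all large $n$?) is decidable [13], and in polynomial time when there is no controller [9].

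Removing the controller helps because runs can be superposed. Every run can be duplicated, so no leader can be elected, and large populations behave like a convex system. This defeats the usual simulations of counter machines. The undecidability proofs known to us for timed networks and timed Petri nets use a controller, a fixed initial marking [17], or an unknown timing parameter [7].

### New results

**Theorem 1.** The following problems are undecidable for simple networks, in both dense and discrete time.

1. *Synchronization:* is there an $n$ for which all $n$ processes can reach a given location $\mathsf{done}$ together?
2. *Cut-off:* is this possible for all sufficiently large $n$?
3. *Fairness:* for some $n$, is there a divergent run in which every process moves infinitely often?
4. *Invariants:* if every location is given the invariant $c\le1$, is there a divergent run for some $n$?

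Problems 3 and 4 remain undecidable if the run must visit $\mathsf{done}$.

Thus universal safety itself is undecidable if only fair runs count, or if invariants are allowed and only divergent runs count. The safety algorithms of [1, 6] concern finite runs.

Adding a transition that deletes tokens from $\mathsf{done}$ gives a direct counterpart to [1]. Existential *coverability* for timed Petri nets is PSPACE-complete, but it is undecidable whether some marking $n\cdot\{(p,0)\}$ with $n\ge1$ can *reach* the empty marking.

**Theorem 2.** The liveness problem of [5] for discrete-time networks without a controller is EXPTIME-complete. Hardness holds for simple networks and the fixed formula $\mathsf{FG}\,p\lor\mathsf{FG}\,\neg p$. It also holds in dense time.

A *(single-path) linear constraint loop* is a convex polyhedron $P\subseteq\mathbb R^k\times\mathbb R^k$ given by rational non-strict inequalities. A *path* is a sequence $z_0,z_1,\dots$ with $(z_t,z_{t+1})\in P$ for all $t$.

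Karimov, Ouaknine and Worrell [14] recently proved that termination from *all* real states is decidable. Termination from a given state was known to be at least as hard as the Positivity problem for linear recurrences. Over $\mathbb Z$, termination from a polyhedron of initial states was known to be Ackermann-hard. See the survey [10].

**Theorem 3.** In some fixed dimension, the following problems are undecidable for linear constraint loops.

1. Over $\mathbb R$ or $\mathbb Q$, with $P$ bounded: is there a path from one given point to another?
2. Over $\mathbb R$ or $\mathbb Q$, with $P$ bounded: is there an infinite path from a given point?
3. Over $\mathbb Z$: is there an infinite path starting in a given polyhedron?

Section 6 derives consequences for linear control and Markov decision processes. Section 7 gives a separate, elementary proof that the multi-clock safety problem posed in [1] is EXPSPACE-complete.

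### The idea

The recurrence $x_{t+1}=\max(Ax_t,0)$ can simulate a Turing machine. Its convex relaxation $x_{t+1}\ge Ax_t$, $x_{t+1}\ge0$ has many spurious solutions. If $A$ is small, however, the true orbit is the unique solution of least total size.

Minimality can itself be certified by linear constraints. The system guesses a solution of the dual linear program, one step at a time, and uses one extra variable to check that the duality gap is zero. Complementary slackness then enforces all the case distinctions.

Linear programs have long been used to evaluate finite circuits [11]. The new point is that one fixed convex relation can certify a computation of unbounded length.

**Notation.** Vector inequalities and $x^+=\max(x,0)$ are coordinatewise. For $x\ge0$ we write $|x|=\sum_i x(i)$. The all-ones vector is $\mathbf 1$.

## 2. Machines as rectified linear recurrences

We use deterministic machines with two binary stacks and a halting state $H$, which has no instructions. Every other state has exactly one instruction for each pair of stack tops in $\{0,1,\text{empty}\}^2$. An instruction gives the next state and, for each stack, keeps it, pushes a bit, or pops an existing top. These machines simulate Turing machines with polynomial overhead.

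The next lemma is a homogeneous version of the construction of Siegelmann and Sontag [15].

**Lemma 4.** From a machine $M$ one can compute a rational $d\times d$ matrix $A$ with $\sum_i|A_{ij}|\le\frac14$ for all $j$, and from an initial configuration a rational vector $b\ge0$ with $|b|=1$, such that the orbit
$$o_1=b,\qquad o_{t+1}=(Ao_t)^+$$
has the following properties, where $H$ also names a coordinate.

- If $M$ halts after $h$ steps, then $o_{4h+1}(H)>0$ and $o_{4h+5}=0$.
- If $M$ does not halt, then $o_t\ne0$ and $o_t(H)=0$ for all $t$.

The construction takes polynomial time, and the entries of $A$ have a polynomially bounded common denominator. If the stacks start empty, $b$ is a standard basis vector.

*Proof.* Encode stacks by $\langle\varepsilon\rangle=0$ and $\langle\beta w\rangle=(2\beta+1+\langle w\rangle)/4$, where $\beta$ is the top bit. The code lies in $[\frac14,\frac12)$ if the top is 0, and in $[\frac34,1)$ if the top is 1.

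Encode a configuration as $(e,\sigma_1,\sigma_2)$, where $e$ is the basis vector of the state and the $\sigma_i$ are the stack codes. The linear form $u=\sum_q e_q$ stands in for the constant 1. One machine step is computed by four layers, each of the form $x\mapsto(Bx)^+$.

1. Copy $e,\sigma_1,\sigma_2$, and compute $r_{ij}=(4\sigma_i-ju)^+$ for $j=0,1,2,3$. Then $r_{i0}-r_{i1}$ is the indicator that stack $i$ is nonempty, and $r_{i2}-r_{i3}$ is the indicator that its top is 1. So each indicator $[\mathrm{top}_i=\tau]$ is a linear form in the outputs of this layer.

2. Copy $u,\sigma_1,\sigma_2$. For the instruction $I$ belonging to state $q$ and tops $\tau_1,\tau_2$, compute
$$\chi_I=\big(e_q+[\mathrm{top}_1=\tau_1]+[\mathrm{top}_2=\tau_2]-2u\big)^+ .$$
This is 1 if $I$ applies and 0 otherwise.

3. Copy each $\chi_I$, and compute $\sigma_{I,i}=(\ell_{I,i}-4(u-\chi_I))^+$. Here $\ell_{I,i}$ is $\sigma_i$, or $(\sigma_i+(2\beta+1)u)/4$, or $4\sigma_i-(2\beta+1)u$, according as $I$ keeps stack $i$, pushes $\beta$, or pops $\beta$. Since $\ell_{I,i}<4$, the result is the new stack code if $I$ applies, and 0 otherwise.

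4. Let the new $e_q$ be the sum of $\chi_I$ over instructions leading to $q$. Let the new $\sigma_i$ be $\sum_I\sigma_{I,i}$.

The output encodes the next configuration, or is zero if the state was $H$.

Arrange the four layers as the blocks of a block-cyclic matrix $A_0$. Start with the initial configuration in the first block and zero in the others. Every layer maps zero to zero, so at most one block is nonzero at any time, and four iterations simulate one machine step. Take $e_H$ as the coordinate $H$.

The entries of $A_0$ are multiples of $\frac14$ bounded by an absolute constant. Divide $A_0$ by a large enough integer of size $O(d)$ to get $A$, and normalize the initial vector to get $b$. This only multiplies each orbit point by a positive number. ∎

Note that $|o_{t+1}|\le|o_t|/4$. Hence $|o_t|\le1$ and $o_t\to0$.

## 3. One convex relation enforces the recurrence

Consider points $z=(a,g,x,y)$ with $a,g\in[0,1]$ and $x,y\in[0,1]^d$. Here $a$ is a start flag, $x$ is the primal vector, $y$ is the dual vector, and $g$ is a budget. Let $P$ be the polytope of pairs $(z,z')$ of such points that satisfy

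$$
\begin{aligned}
a'&=0, &&(1)\\
x'&\ge Ax+ab, &&(2)\\
y&\le\tfrac12\mathbf 1+A^{\mathsf T}y', &&(3)\\
g'&\le g-\tfrac12|x|+a, &&(4)\\
g'&\le b\cdot y'+1-a. &&(5)
\end{aligned}
$$

Put $s=(1,0,0,0)$ and $f=(0,0,0,0)$. Then $(f,f)\in P$.

**Lemma 5 (main lemma).**

(a) Every infinite path of $P$ from $z_0=s$ satisfies $x_t=o_t$ for all $t\ge1$.

(b) An infinite path from $s$ exists. If $o_T=0$, it can be chosen rational, with $z_t=f$ for all $t\ge T$.

*Proof.* Given sequences $(x_t)$ and $(y_t)$ in $[0,1]^d$, define for $t\ge1$
$$w_1=b,\qquad w_{t+1}=Ax_t,\qquad v_t=\tfrac12\mathbf 1+A^{\mathsf T}y_{t+1}.$$
The bound on the columns of $A$ gives $v_t\in[\frac14,\frac34]^d$. Since $v_t\cdot x_t=\frac12|x_t|+y_{t+1}\cdot w_{t+1}$, we have the identity
$$
y_t\cdot(x_t-w_t)+(v_t-y_t)\cdot x_t=\tfrac12|x_t|+y_{t+1}\cdot w_{t+1}-y_t\cdot w_t. \tag{6}
$$

(a) On a path from $s$ we have $a_t=0$ for $t\ge1$. Constraints (2) and (3) say that $x_t\ge w_t$ and $y_t\le v_t$ for $t\geq 1$. So both inner products on the left of (6) are sums of nonnegative terms.

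Apply (4) at all times $t\ge1$ and (5) at time 0. As $g_t\ge0$, this gives
$$\tfrac12\sum_{t\ge1}|x_t|\le g_1\le b\cdot y_1 .$$
In particular $x_t\to0$, and so $y_{t+1}\cdot w_{t+1}\to0$.

Now sum (6) over $t\ge1$. The right side telescopes to $\frac12\sum_t|x_t|-b\cdot y_1\le0$. Hence every term on the left vanishes.

Fix $t$ and a coordinate $i$. If $x_t(i)>0$, then $y_t(i)=v_t(i)>0$, and therefore $x_t(i)=w_t(i)$. If $x_t(i)=0$, then $w_t(i)\le0$. Thus $x_t=w_t^+$, and $x_t=o_t$ follows by induction.

(b) For $t\ge1$ put $a_t=0$ and $x_t=o_t$. Choose the $y_t$ so that
$$
y_t(i)=\begin{cases}\tfrac12+(A^{\mathsf T}y_{t+1})(i)&\text{if }o_t(i)>0,\\ 0&\text{otherwise.}\end{cases}\tag{7}
$$
The right side of (7) maps sequences in $[0,1]^d$ to sequences in $[0,1]^d$ and contracts the supremum distance by a factor $\frac14$. So a solution exists. Put $g_t=y_t\cdot x_t\in[0,1]$.

By construction, both inner products on the left of (6) vanish. Hence $g_t=y_t\cdot w_t$, which gives $g_1=b\cdot y_1$ and $g_{t+1}=g_t-\frac12|x_t|$. Constraints (1)–(5) now hold at every time, including time 0 with $z_0=s$.

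If $o_T=0$, then $z_t=f$ for $t\ge T$. The earlier $y_t$ are rational by backward induction in (7). ∎

To implement $P$ by a population, we move it into a probability simplex. Let $\Sigma$ consist of two letters $\mathsf{init}$ and $\mathsf{fin}$, together with one letter for each of the $D=2d+1$ coordinates of $(g,x,y)$. Let $\Delta$ be the set of distributions on $\Sigma$, and let $\delta_i$ be the point mass at $i$.

Map $z$ to the vector with weight $a$ on $\mathsf{init}$, weights $(g,x,y)/D$ on the coordinate letters, and the remainder of a total weight 1 on $\mathsf{fin}$. This map is affine and injective. It sends $s$ to $\delta_{\mathsf{init}}$, $f$ to $\delta_{\mathsf{fin}}$, and every point with $a=0$ into $\Delta$.

Let $R$ be the image of $P$, intersected with $\Delta\times\Delta$. The paths of $P$ from $s$ correspond exactly to the paths of $R$ from $\delta_{\mathsf{init}}$. Since weights sum to 1, constant terms can be absorbed, and we can write
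$$
R=\{(z,z')\in\Delta\times\Delta:\ \alpha_r\cdot z+\beta_r\cdot z'\ge0\ \text{ for }r=1,\dots,m\}\tag{8}
$$
with integer vectors $\alpha_r,\beta_r$. If $M$ starts with empty stacks, Lemma 4 shows that $|\Sigma|$, $m$ and the absolute values of all coefficients are polynomial in the size of $M$.

**Corollary 6.** $R$ is convex and contains $(\delta_{\mathsf{fin}},\delta_{\mathsf{fin}})$. Moreover:

(a) If $M$ halts after $h$ steps, then $R$ has a rational path from $\delta_{\mathsf{init}}$ to $\delta_{\mathsf{fin}}$ of every length $T\ge4h+5$.

(b) If $R$ has an infinite path from $\delta_{\mathsf{init}}$ taking only finitely many values, then $M$ halts. In particular, $M$ halts if $\delta_{\mathsf{fin}}$ is reachable from $\delta_{\mathsf{init}}$.

*Proof.* Part (a) follows from Lemmas 4 and 5(b). In (b), Lemma 5(a) shows that $o_t$ takes finitely many values. Since $o_t\to0$, it is eventually zero, so $M$ halts. A path that reaches $\delta_{\mathsf{fin}}$ can be extended by staying there. ∎

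## 4. Undecidability for timed networks

### Implementing one step of $R$

We write $q[0]$, $q[1]$ and $q[*]$ for a participant in location $q$ with guard $c=0$, $c=1$ and *true*, respectively. Every edge resets the clock.

Each process holds a letter $i$ and guesses its next letter $j$. The population then checks the inequalities (8) by cancelling positive against negative charges, as in population protocols [8].

Put $\kappa_r(i,j)=\alpha_r(i)+\beta_r(j)$, and let $W$ bound the absolute values of these numbers. The locations are the letters of $\Sigma$ and the tuples $(i,j,r,v)$ with $i,j\in\Sigma$, $1\le r\le m$ and $v\in\{-W,\dots,W\}$. We call $v$ the *charge* at *stage* $r$. The rules are:

- **Choose.** $i[1]\to(i,j,1,\kappa_1(i,j))$, for $j\ne\mathsf{init}$.
- **Cancel.** $(i,j,r,v)[0],\ (i',j',r,v')[0]\ \to\ (i,j,r,v-1),\ (i',j',r,v'+1)$, for $v>0>v'$.
- **Pass.** For $v\ge0$: $(i,j,r,v)[0]\to(i,j,r+1,\kappa_{r+1}(i,j))$ if $r<m$, and $(i,j,m,v)[0]\to j$.

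A process that takes Choose *starts a check*, and it *finishes* the check on reaching $j$. A check has boundedly many moves, and a process can start at most one check per instant. If time passes before it finishes, the process never moves again.

**Lemma 7.**

(a) Let $C\neq\emptyset$ be the set of processes that start a check at time $t$, and suppose they all finish. Let $z$ and $z'$ be the distributions of their old and new letters. Then $(z,z')\in R$.

(b) Suppose $n$ processes with clock value 1 have letter distribution $z$. If $(z,z')\in R$ and $nz'$ is integral, they can all complete a check in zero time and end with distribution $z'$.

*Proof.* For a set $C$ of processes with chosen pairs $(i,j)$, the charges with which they enter stage $r$ sum to $|C|(\alpha_r\cdot z+\beta_r\cdot z')$.

(a) Only members of $C$ can take Cancel at time $t$. Cancel preserves the total charge of a stage, and each member of $C$ leaves each stage with a nonnegative charge. So all these sums are nonnegative.

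(b) Assign new letters according to $z'$, and let all processes go through the stages together. The total charge of a stage is nonnegative. So while some charge is negative, another is positive and Cancel applies. Once no negative charge remains, all processes take Pass. ∎

### Proof of Theorem 1

Let $M$ start with empty stacks. Take the network above with initial location $\mathsf{init}$. Add a location $\mathsf{done}$ and the rules
$$
\mathsf{fin}[1]\to\mathsf{done},\qquad
\mathsf{done}[*]\to\mathsf{done},\qquad
\mathsf{done}[*],\ \mathsf{init}[*]\to\mathsf{done},\ \mathsf{done}.
$$
This network is simple. We show that each of the four questions has answer yes exactly when $M$ halts.

**Suppose $M$ halts.** Take a rational path $z_0,\dots,z_T$ from Corollary 6(a), with common denominator $N$. By Lemma 7(b), $N$ processes can follow it, reaching $z_t$ at time $t$. At time $T+1$ they all enter $\mathsf{done}$.

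Any further processes can wait in $\mathsf{init}$ and then be taken to $\mathsf{done}$ by the last rule. So every size $n\ge N$ synchronizes, and questions 1 and 2 have answer yes.

For $n=N$, let each process continue by taking the loop at $\mathsf{done}$ once per time unit. This run is divergent, respects $c\le1$, visits $\mathsf{done}$, and moves every process infinitely often. So questions 3 and 4 have answer yes.

**Conversely,** a yes to any of the four questions gives a yes to question 3. A synchronizing run can be extended using the loop at $\mathsf{done}$. Under the invariant $c\le1$, divergence forces every process to move infinitely often.

So consider a divergent run in which every process moves infinitely often. Its first move must be a Choose at time 1. Let $S\ne\emptyset$ be the set of processes that start a check at time 1. The other processes never start a check, since they can only go from $\mathsf{init}$ to $\mathsf{done}$.

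No process gets stuck, so every check is finished at the instant it starts. Also, a process in $\Sigma\setminus\{\mathsf{init}\}$ must move when its clock equals 1. By induction on the integer $t\ge1$, each member of $S$ therefore does exactly one of the following at time $t$:

- it completes a check;
- it moves from $\mathsf{fin}$ to $\mathsf{done}$;
- it is already in $\mathsf{done}$ and stays there.

Let $z_t$ be the distribution of the locations of $S$ after all moves at time $t$, counting $\mathsf{done}$ as $\mathsf{fin}$. Then $z_0=\delta_{\mathsf{init}}$. By Lemma 7(a), $(z_{t-1},z_t)$ is a convex combination of a point of $R$ and $(\delta_{\mathsf{fin}},\delta_{\mathsf{fin}})$. It therefore lies in $R$.

All coordinates of all $z_t$ are multiples of $1/|S|$, so this infinite path takes finitely many values. By Corollary 6(b), $M$ halts. The argument is the same in dense and discrete time. ∎

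For fixed $n$, synchronization is a decidable question about one timed automaton. Consequently, no computable function of the network bounds the least size at which it synchronizes.

## 5. Liveness is EXPTIME-complete

Without fairness, processes may drop out and corrupt the simulation. But each process can drop out only once. If the simulation is restarted periodically, it must eventually run without losses. We obtain an exponentially long period from cycles of prime length, a device going back to [16].

### Proof of Theorem 2

Membership in EXPTIME is proved in [5]. For hardness, fix a language in EXPTIME and an input word. In polynomial time we construct a machine $M$, started with empty stacks, and a number $k$ in unary. If the word is in the language, $M$ halts after some number $h$ of steps with $4h+6\le2^k$. Otherwise $M$ runs forever.

Let $p_1,\dots,p_k$ be the first $k$ primes, which are polynomially bounded. Put $L=p_1\cdots p_k\ge2^k$.

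Take the network of Lemma 7, without $\mathsf{done}$, and modify it as follows.

- **Start.** Add a new initial location $\mathsf{boot}$. A process becomes a *worker* by $\mathsf{boot}[0]\to\mathsf{init}$, or a *timer* by $\mathsf{boot}[0]\to\tau_{\ell,0}$ for some $1\le\ell\le k$.
- **Timers.** Add $\tau_{\ell,v}[1]\to\tau_{\ell,(v+1)\bmod p_\ell}$ for $0\le v<p_\ell$.
- **Checks.** Replace Choose by
$$i[1],\ \tau_{\ell,v}[0]\ \to\ (i,j,1,\kappa_1(i,j)),\ \tau_{\ell,v}\qquad(v\ne0,\ j\ne\mathsf{init}).$$
- **Restarts.** Add $\mathsf{fin}[1]\to\rho_0$ and $\rho_k[0]\to\mathsf{init}$, and for $1\le\ell\le k$ add
$$\rho_{\ell-1}[0],\ \tau_{\ell,0}[0]\ \to\ \rho_\ell,\ \tau_{\ell,0}.$$

This network is simple. It has polynomial size because the coefficients in (8) are polynomially bounded.

All moves occur at integer times, with finitely many at each instant. If a timer is in $\tau_{\ell,v}$ with clock 0 at time $t$, then $t\equiv v\pmod{p_\ell}$. So a check can start only when $L\nmid t$, and a restart can finish only when $L\mid t$.

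Label only $\rho_k$ with $p$. A process violates $\mathsf{FG}\,p\lor\mathsf{FG}\,\neg p$ exactly when it completes infinitely many restarts. We show that this is possible if and only if $M$ halts.

**Suppose $M$ halts.** Corollary 6(a) gives a rational path from $\delta_{\mathsf{init}}$ to $\delta_{\mathsf{fin}}$ of length $L-1$, with some common denominator $N$. Use $N$ workers and one timer per prime, and let the timers move first at each instant. The workers follow the path at times $1,\dots,L-1$ and all restart at time $L$. This repeats forever.

**Conversely,** suppose some process restarts infinitely often. Let $S\ne\emptyset$ be the set of workers that move infinitely often. Choose a positive multiple $t_0$ of $L$ later than the last move of every other worker.

At every positive integer time, each member of $S$ completes a check or a restart, since otherwise it would be stuck. At times $t_0$ and $t_0+L$ all of them must restart. So all are in $\mathsf{init}$ after time $t_0$, and all are in $\mathsf{fin}$ after time $t_0+L-1$.

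At each integer time strictly between $t_0$ and $t_0+L$, the processes that start a check are exactly those of $S$, and they all finish. Lemma 7(a), whose proof is unaffected by the timers, gives a path of $R$ from $\delta_{\mathsf{init}}$ to $\delta_{\mathsf{fin}}$. Hence $M$ halts.

Finally, in [5] all rules have the same number of participants. To match this format, replace each one-participant rule $e$ by $(e,e)$. Every new run is simulated by an old run. Every old run is simulated by a new one in which each process has a twin. So the single-process traces are unchanged. ∎

## 6. Loops, linear control and Markov decision processes

### Proof of Theorem 3

Fix a universal machine $M$. Then $A$ and the dimension are fixed, and only $b$ depends on the input.

(1) By Lemmas 4 and 5, and because $(f,f)\in P$, the point $f$ is reachable from $s$ if and only if $M$ halts. In that case a rational path exists.

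(2) Let $P^\circ$ be $P$ with the extra constraint $x(H)=0$. By Lemmas 4 and 5(a):

- if $M$ halts, then $P^\circ$ has no infinite path from $s$;
- if $M$ does not halt, then $P$ and $P^\circ$ have the same infinite paths from $s$.

Together with Lemma 5(b), this shows that $P^\circ$ has an infinite real path from $s$ exactly when $M$ does not halt.

Over $\mathbb Q$, it shows that $M$ halts exactly when $P$ has an infinite rational path from $s$ and $P^\circ$ has none. Two calls to a decision procedure would thus decide halting.

(3) Add a variable $N$ with $N'=N$. Multiply every constant term in the constraints of $P$, including the bounds on the variables, by $N$. Take the initial polyhedron $\{(Ns,N):N\ge1\}$.

An infinite integer path, divided by $N$, is a path of $P$ from $s$ with finitely many values. So $M$ halts, as in Corollary 6(b). Conversely, if $M$ halts, clear denominators in the path of Lemma 5(b). ∎

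The two problems below were known to be Positivity-hard: see [12] for the first and [4] for the second. Undecidability of the first was known for non-convex control sets [12].

**Corollary 8.** The following problems, with rational data, are undecidable.

(a) Given a linear system $\xi_{t+1}=E\xi_t+Bu_t$, convex polytopes $X$ and $U$, and a state $\xi_0$: can $\xi_0$ be steered to the origin with $\xi_t\in X$ and $u_t\in U$ throughout?

(b) Given a finite Markov decision process, an initial distribution and a convex polytope $X$ of distributions: is there a strategy that keeps the state distribution in $X$ forever?

*Proof.* (a) Use states $(\lambda,z,z')$, the dynamics $(\lambda,z,z')\mapsto(0,z',u)$, and the unit cube as $U$. Let $\xi_0=(1,0,s)$, and let $X$ be the convex hull of $\xi_0$ and $\{0\}\times P$. From time 1 on, the state constraint says exactly that $(z,z')\in P$. So the origin is reachable if and only if $P$ has a path from $s$ to $f$.

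(b) Let $R^\circ$ be the simplex version of $P^\circ$. The states are $(\Sigma\cup\{\star\})\times\Sigma$, and all mass starts in $(\star,\mathsf{init})$. Action $\ell\in\Sigma$ leads from $(i,j)$ to $(j,\ell)$. Let $X$ consist of the distributions whose pair of marginals lies in the convex hull of $R^\circ$ and $(\delta_\star,\delta_{\mathsf{init}})$.

From time 1 on, $\star$ has no mass, so the constraint says that the pair of marginals lies in $R^\circ$. The first marginal always equals the previous second marginal. A randomized time-dependent strategy can choose each new second marginal freely. So a safe strategy exists if and only if $R^\circ$ has an infinite path from $\delta_{\mathsf{init}}$. ∎

## 7. Universal safety with several clocks

**Proposition 9.** Universal safety for timed networks with arbitrarily many clocks and no controller is EXPSPACE-complete. Hardness holds with constants at most 1, and also with one clock and binary constants.

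*Proof.* The upper bound is proved in [6]. For hardness, take a deterministic Turing machine using exponential space, with its state written into the scanned cell. Write its successive configurations as one word $\gamma_1\gamma_2\cdots$, each taking $N=2^k$ symbols including a leading separator $\#$. There is a local rule $F$ with
$$\gamma_t=F(\gamma_{t-N-1},\gamma_{t-N},\gamma_{t-N+1})\qquad(t>N+1),$$
and $F$ maps three blanks to a blank. The prefix $\gamma_1\cdots\gamma_{N+1}$ consists of a polynomial number $\ell$ of explicit symbols, then blanks, then $\#$.

First use one clock, reset on every edge, and a location $\langle\gamma\rangle$ for each symbol $\gamma$. From the initial location, a process may enter $\langle\gamma_t\rangle$ under guard $c=t$, for $1\le t\le\ell$ and for $t=N+1$. It may enter the blank location under guard $\ell+1\le c\le N$. Three processes in $\langle\alpha\rangle,\langle\beta\rangle,\langle\gamma\rangle$ with clocks $N+1,N,N-1$ may move together to $\langle F(\alpha,\beta,\gamma)\rangle$.

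By induction on the run, only $\langle\gamma_t\rangle$ can be entered at an integer time $t$, and only the blank location at other times. Conversely, $\langle\gamma_t\rangle$ can be entered at time $t$ in a large enough network. This follows by induction on $t$, superposing runs that supply the three predecessors. So the location of some accepting symbol is reachable exactly when the machine accepts.

To remove the large constants, replace $c$ by a binary counter made of a tick clock $e$ and bit clocks $c_0,\dots,c_k$. When $e=1$, the process resets $e$ and sweeps through the bits under guard $e=0$. It reads $c_j=1$ as bit 0 and $c_j>1$ as bit 1. It writes the incremented number by resetting exactly the clocks whose new bit is 0. On overflow, or after a missed tick, it is stuck.

The number written equals the time since all clocks were last reset. During a sweep, the process compares this number with the constants of one guard of its choice. If that guard holds, it may take the corresponding edge at once, resetting all clocks. This needs polynomially many locations and reproduces the integer-time behaviour above. ∎

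## 8. What remains open

We do not settle whether liveness is decidable in dense time without fairness or invariants; Theorem 2 gives only a lower bound there. Theorem 3 relies on nondeterminism and on given initial states. It does not settle the Skolem or Positivity problems, or termination from all states over $\mathbb Q$ or $\mathbb Z$.
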